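\documentclass[10pt]{amsart}
\usepackage{amssymb}
\def\op{\overline\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\esssup}{\operatorname{ess-sup}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{{\varepsilon}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\MM}{{\mathcal M}}

\begin{document}

\title{Quantitative transversality for arbitrary rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be any rational map other than a flexible Latt\`es map. We show that the effect of an infinitesimal quasiregular perturbation on the first $n$ iterates of the critical points is reproduced by a rational perturbation, with a loss of at most $e^{C(\ln n)^3}$. It follows that a critical orbit is exponentially sensitive to the parameter if and only if it is exponentially sensitive to errors in the dynamical plane. For every $z^d+c$ with connected Julia set and no attracting cycle, the upper Lyapunov exponents in the parameter and in the dynamical plane coincide.
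\end{abstract}

\maketitle

\section{Introduction}

A basic problem in holomorphic dynamics is to understand how critical orbits respond to a change of parameter. Closing lemmas, parameter exclusion and the similarity between Julia sets and bifurcation loci all depend on some form of \emph{transversality}: expansion along a critical orbit should force this orbit to move fast with the parameter.

Let $R$ be a rational map of degree $d\geq 2$, let $c$ be a critical point and let $c_k=R^k(c)$. If $R$ is perturbed in the direction of a vector field $v$, then $c_n$ moves with speed
\begin{equation} \label{speed}
\partial_v R^n(c)=\sum_{k=1}^n DR^{n-k}(c_k)\,v(c_{k-1}).
\end{equation}
The terms of this sum can be exponentially large. However, rational perturbations form a space of dimension only $2d+1$, and the terms might cancel for all of them.

Such a cancellation is known not to occur when $\sum |DR^k(c_1)|^{-1}<\infty$ and continuous functions on $\omega(c)$ can be approximated by holomorphic ones. This is the work of Levin \cite{Le1}, \cite{Le2}, Makienko \cite{M} and Avila \cite{A}; see also Tsujii \cite{T} and Astorg \cite{As}. Without summability there are criteria for instability under other hypotheses on the critical orbit (\cite{Le1}, \cite{CMP}, \cite{CM}), but we know of no lower bound for (\ref{speed}) which is valid for general rational maps.

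A way around the lack of perturbations is to allow quasiregular ones, which are easy to localize, and then to realize them by rational maps. Avila \cite{A} did this for perturbations which are holomorphic near the Julia set, and Rivera-Letelier \cite{R} for backward contracting maps. For quadratic-like maps, the infinitesimal form of the realization is Lyubich's splitting of a holomorphic perturbation into a vertical and a horizontal part \cite{Ly}.

In this paper we prove an infinitesimal realization theorem with no hypothesis on expansion, on recurrence, or on the Julia set, which may be the whole sphere. Let us call a continuous vector field $v$ along $R$ \emph{quasiregular} if its distributional derivative $\op v$ is a function and
$$
\|v\|=\sup|v|+\esssup \frac{|\op v|}{|DR|}<\infty .
$$
The holomorphic ones form the tangent space $T_R\Rat_d$ to the space of rational maps.

\begin{thm}[see Theorem \ref{real}] \label{A}
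Let $R$ be a rational map which is not a flexible Latt\`es map. Then there exists $C>0$ such that the following holds with $Q(n)=e^{C(\ln n)^3}$. For every $n\geq2$ and every quasiregular vector field $v$ there exists $w\in T_R\Rat_d$ such that $\|w\|\leq Q(n)\|v\|$ and
$$
|\partial_vR^m(c)-\partial_wR^m(c)|\leq Q(n)\|v\|
$$
for all critical points $c$ and all $m\leq n$.
\end{thm}

The trivial bound is exponential in $n$, and for flexible Latt\`es maps no subexponential bound holds. Theorem \ref{A} gives at once a finite time transversality theorem for several critical points (Corollary \ref{trans}). It also allows us to treat orbits with arbitrary recurrence. Let
$$
S_n(c)=\sup_{w\in T_R\Rat_d,\ \|w\|\leq1}|\partial_wR^n(c)|,
\qquad
G_n(c)=\max_{1\leq k\leq n}|DR^{n-k}(c_k)| .
$$

\begin{thm}[see \S\ref{growth}] \label{B}
Let $R$ be a rational map which is not a flexible Latt\`es map, and let $c$ be a critical point. Then
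$$
\limsup \frac1n\ln S_n(c)>0 \quad\text{if and only if}\quad \limsup\frac1n\ln G_n(c)>0 .
$$
In this case there exists $\kappa>0$ such that, for infinitely many $n$, some rational map $e^{-\kappa n}$-close to $R$ has a critical point $e^{-\kappa n}$-close to $c$ which is fixed by its $n$-th iterate.
\end{thm}

This applies in particular whenever the \emph{upper} Lyapunov exponent of the critical value is positive. The difficult implication is the one from the dynamical plane to the parameter; for a sharp result in the opposite direction see \cite{DGV}.

In the Appendix we determine the exact rate of growth for unicritical polynomials.

\begin{thm} \label{C}
Let $p_c(z)=z^d+c$ have connected Julia set and no attracting cycle in $\C$. Then
$$
\ln\max_{m\leq n}\left|\frac{d}{dc}p_c^m(0)\right|=\ln\max_{m<n}|Dp_c^m(c)|+o(n).
$$
In particular $\limsup\frac1n\ln|\frac{d}{dc}p_c^n(0)|=\limsup\frac1n\ln|Dp_c^n(c)|$.
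\end{thm}

Problem 1 of \cite{A} asks whether $\frac{d}{dc}p_c^n(0)$ is unbounded for all non-hyperbolic parameters, and it is answered there in the summable case. Theorem \ref{C} gives an affirmative answer unless the Lyapunov exponent of the critical value exists and is zero. We do not settle this remaining case.

Let us describe the proof of Theorem \ref{A}. As in \cite{T}, \cite{E}, \cite{Le1} and \cite{M}, the problem is dual to one about the push-forward of quadratic differentials. Those works use Thurston's observation \cite{DH} that there is no invariant differential. We have to exclude differentials which are only \emph{almost} invariant and have an unbounded number of poles, so that there is no limit to take. We first find a small disk on which such a differential is very close to one with a single pole. A large residue means a large derivative of some iterate. A rescaling argument then shows that a definite part of the mass of a smaller disk cancels under this iterate, which contradicts almost invariance.

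\subsection{Notation and definitions}

We write $B(x,r)$ for the disk of radius $r$ around $x$, $\D_r=B(0,r)\subset\C$ and $\D=\D_1$. Vectors, covectors and derivatives are measured in the spherical metric on $\overline\C$, and in the Euclidean metric on domains given as subsets of $\C$. We let $L=\max|DR|>1$. The letter $C$ denotes large constants which depend only on $R$. A vector field along $R$ assigns to $z$ a vector at $R(z)$.

A qc vector field is a continuous vector field $\beta$ on $\overline\C$ with $\op\beta\in L^\infty$. We let $\|\beta\|=\sup|\beta|+\|\op\beta\|_\infty$, so that $\|\beta\circ R\|=\|\beta\|$. For a bounded Beltrami differential $\sigma$,
\begin{equation} \label{beta}
\beta_\sigma(x)=-\frac1\pi\int_\C\frac{x(x-1)}{z(z-1)(z-x)}\,\sigma(z)\,|dz|^2
\end{equation}
is the unique qc vector field with $\op\beta_\sigma=\sigma$ which vanishes at $0$, $1$ and $\infty$. It satisfies $\|\beta_\sigma\|\leq C\|\sigma\|_\infty$.

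For an integrable quadratic differential $q$ we let $\|q\|=\int|q|$. The push-forward is defined by $\int (R_*q)\,\sigma=\int q\,(R^*\sigma)$, and $\|R_*q\|\leq\|q\|$. If $q=(m/(z-x)+O(1))\,dz^2$, its residue $\Res_xq$ is the covector $m\,dz$ at $x$. It does not depend on the coordinate.

\section{Rational maps}

In \S\S\ref{line}--\ref{almost} we assume that $R$ is not postcritically finite.

\subsection{Line fields} \label{line}

Let $\GG_\rho$ be the family of holomorphic maps $g:\D_\rho\to\overline\C$ with $|Dg|\leq L$ and $|Dg(0)|\geq1$. Let $p_1,p_2,\ldots$ be the repelling periodic points of $R$. The first part of the next lemma is a variant of McMullen's argument on holomorphic line fields (\cite{Mc}, Chapter 3).

\begin{lemma} \label{field}
If $\rho$ is large enough, every $g\in\GG_\rho$ has the following properties.
\begin{enumerate}
\item For every Beltrami differential $\sigma$ with $\|\sigma\|_\infty\leq1$ and every $\omega\in\C$ with $|\omega|=1$,
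$$
\int_{\D_\rho}\Big(2-\Re\big(\omega\,g^*\sigma+\omega\,(R\circ g)^*\sigma\big)\Big)\geq\frac1\rho .
$$
\item For some $i\leq\rho$, $g$ has an inverse branch defined on $B(p_i,1/\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_k\in\GG_{\rho_k}$ with $\rho_k\to\infty$. We may assume that $g_k$ converges to a non-constant map $g:\C\to\overline\C$. Since $J(R)$ is uncountable, $g$ takes some non-critical point to $J(R)$. So $g$ has an inverse branch near some $p_i$, and (2) holds for large $k$.

Suppose that (1) fails for $g_k,\sigma_k,\omega_k$. We may assume that $\omega_k\to\omega$ and that $\sigma_k\to\sigma$ in the weak$^*$ topology. A change of variables on disks where $R\circ g$ is univalent shows that the pullbacks converge weakly as well. The integrands are non-negative, so
$$
g^*\sigma=(R\circ g)^*\sigma=\overline\omega\quad\text{almost everywhere.}
$$
If a local conformal map $\phi$ satisfies $g\circ\phi=g$ or $g\circ\phi=R\circ g$, it preserves this constant Beltrami differential. Then $\phi'$ is real, hence constant, so $\phi$ is affine and the relation holds on all of $\C$.

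Let $\Gamma$ be the group of affine maps with $g\circ\phi=g$. Since $g$ is not constant, $\Gamma$ is a discrete group of maps $z\mapsto\pm z+b$. It is transitive on the fibers of $g$ over regular values, so $g$ induces an injective map $\C/\Gamma\to\overline\C$. The fixed points of the involutions of $\Gamma$ form at most four orbits, and $g$ omits at most two values. Thus $g$ is a covering over the complement of a finite set $\Sigma$. There is also an affine map $\phi$ with $R\circ g=g\circ\phi$.

Let $U$ be a disk disjoint from $\Sigma$ and let $U'$ be a component of $R^{-n}(U)$. Since $R^n\circ g=g\circ\phi^n$ is a covering over $U$, it has an inverse branch $\psi:U\to g^{-1}(U')$. Then $g\circ\psi\circ R^n$ is the identity on an open subset of $U'$, hence on $U'$. So the critical values of all iterates of $R$ lie in $\Sigma$, and $R$ is postcritically finite, a contradiction.
\end{proof}

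From now on we fix such a $\rho>16$.

\subsection{Expanded disks}

Let $N$ be a large integer, let $h:\C\to\overline\C$ be a Moebius map with $|Dh|\leq16N$, and let $F_j=R^j\circ h$. Given an integer $T\geq N$, let us say that a disk $B(x,r)\subset\C$ with $r\leq1$ is \emph{$T$-expanded} if
$$
|DF_j(x)|\geq\rho T/r\quad\text{for some } j\leq T .
$$
The following is a version of Zalcman's lemma \cite{Z} in which the scale is prescribed. This is possible because one iterate increases derivatives by at most $L$.

\begin{lemma} \label{rescale}
If $B(x,r)$ is $T$-expanded, there exist $j\leq T$ and a disk $B(y,r/T)\subset B(x,r)$ such that $g(\zeta)=F_j(y+r\zeta/(\rho T))$ belongs to $\GG_\rho$.
\end{lemma}

\begin{proof}
Let $B_j=\{z:|z-x|\leq r(1-j/T)\}$. Let $j\leq T$ be minimal such that $|DF_j(y)|\geq\rho T/r$ for some $y\in B_j$. Since $|Dh|<\rho T/r$, we have $j\geq1$. On $B(y,r/T)\subset B_{j-1}$ we get $|DF_j|\leq L|DF_{j-1}|\leq L\rho T/r$.
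\end{proof}

\begin{lemma} \label{many}
Let $B(x,r)$ be $N$-expanded and let $k\geq1$. Then $B(x,r)$ contains $k$ points, at mutual distances at least $e^{-Ck}r/N$, at which $|DF_j|\geq e^{N/C}/(Cr)$ for some $j\leq2N$.
\end{lemma}

\begin{proof}
For each of the finitely many points $p=p_i$, $i\leq\rho$, fix a repelling periodic point $y_0\neq p$ very close to $p$. Let $y_0,y_1,\ldots\in B(p,1/(2\rho))$ be its orbit under the local inverse of the return map at $p$. By linearization, $y_1,\ldots,y_k$ are at mutual distances at least $e^{-Ck}$. The orbit of $y_l$ follows one repelling cycle and then lands on a repelling cycle, so $|DR^N(y_l)|\geq e^{N/C}/C$ for all $l$.

Let $j,y,g$ be given by Lemma \ref{rescale}, and let $\psi:B(p,1/\rho)\to\D_\rho$ be an inverse branch of $g$ as in Lemma \ref{field}. Let $x_l=y+r\psi(y_l)/(\rho N)$. These points are separated as required because $g$ is $L$-Lipschitz. By Cauchy's estimate $|D\psi(y_l)|\leq C$, which gives the bound for $|DF_{j+N}(x_l)|$.
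\end{proof}

An almost invariant differential cannot be close to a large constant on an expanded disk:

\begin{lemma} \label{cancel}
Let $q$ be an integrable quadratic differential with $\|q-R_*q\|\leq1$, and write $h^*q=\varphi\,dz^2$. If $B(x,r)$ is $T$-expanded, it contains a disk $B'$ of radius $r/T$ such that, for every $b\in\C$,
$$
\frac{|b|\,r^2}{\rho^3T^2}\leq2T+1+4\int_{B'}|\varphi-b| .
$$
\end{lemma}

\begin{proof}
Let $\sigma=\overline q/|q|$ (and $\sigma=0$ where $q=0$), and let $\sigma_j=F_j^*\sigma$. Since $\|q-R_*^jq\|\leq j$,
$$
\int_\C\big(|\varphi|-\Re(\varphi\sigma_j)\big)=\Re\int(q-R_*^jq)\,\sigma\leq j ,
$$
and the integrand on the left is non-negative. Let $j$ and $B'=B(y,r/T)$ be as in Lemma \ref{rescale}. Then
$$
\int_{B'}\big(2|\varphi|-\Re(\varphi\sigma_j+\varphi\sigma_{j+1})\big)\leq2T+1 .
$$
Replacing $\varphi$ by $b$ changes the integrand by at most $4|\varphi-b|$. By Lemma \ref{field}, the new integral is at least $|b|\,\rho^{-1}(r/(\rho T))^2$.
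\end{proof}

\subsection{Almost invariant differentials} \label{almost}

The next lemma involves no dynamics. It finds a cluster of poles which carries a large mass and behaves like a single pole.

\begin{lemma} \label{cluster}
There is an absolute constant $C_0$ with the following property. Let $P\subset\overline\D_{1/4}$ have at most $N$ points, and let
$$
\varphi(z)=\sum_{a\in P}\frac{m_a}{z-a},\qquad\sum m_a=0,\qquad\sum|m_a|\leq e^{N^2}.
$$
Let $p\geq1$ and $K=2^p$, and assume that $\int_\D|\varphi|>C_0N^{p+3}K$. Then there exist a disk $B(y,r)\subset\D$ and a function $\varphi_0$, holomorphic on $B(y,r)$ except for a simple pole at $y$ with residue $b$, such that $t=|b|r$ satisfies
\begin{equation} \label{cl}
t\geq K,\qquad\int_\D|\varphi|\leq C_0N^{p+3}t,\qquad\int_{B(y,r)}|\varphi-\varphi_0|\leq C_0N^3\frac tK .
\end{equation}
\end{lemma}

\begin{proof}
Let $B$ be any disk of radius $r\leq1$ and let $s=\min\{|a-a'|,r\}$. The integral of $|(z-a)^{-1}-(z-a')^{-1}|$ over $B$ is $O(s(1+\ln(1/s)))$. Considering separately $s\geq e^{-N^2}$ and $s<e^{-N^2}$, we see that if $|m|\leq e^{N^2}$ then
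\begin{equation} \label{dipole}
\int_B\left|\frac m{z-a}-\frac m{z-a'}\right|\leq C_0N^2\max\{1,|m|s\} .
\end{equation}

For $S\subset P$ let $m(S)=\sum_{a\in S}m_a$. Take a spanning tree of $S$ of minimal total length, and a vertex $y$ whose removal leaves components with at most $\#S/2$ vertices. For $a\in S\setminus\{y\}$, let $a'$ be the neighbor of $a$ in the direction of $y$, and let $S_a$ be the set of vertices separated from $y$ by the edge $[a,a']$. Then $\#S_a\leq\#S/2$, and $\dist(S_a,S\setminus S_a)=|a-a'|$ by minimality. Comparing residues,
\begin{equation} \label{tree}
\sum_{a\in S}\frac{m_a}{z-a}-\frac{m(S)}{z-y}=\sum_{a\in S\setminus\{y\}}m(S_a)\left(\frac1{z-a}-\frac1{z-a'}\right).
\end{equation}

For $\emptyset\neq S\neq P$ let $t(S)=|m(S)|\dist(S,P\setminus S)$. Choose $S$ which maximizes $t(S)/(\#S)^p$, and let $t=t(S)$, $b=m(S)$ and $r=\dist(S,P\setminus S)\leq1/2$. Then $t(S')\leq N^pt$ for all $S'$, and $t(S')\leq t/K$ if $\#S'\leq\#S/2$.

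Applying (\ref{tree}) to $P$ and using (\ref{dipole}), we get $\int_\D|\varphi|\leq C_0N^3\max\{1,N^pt\}$. This gives the first two inequalities in (\ref{cl}). Now apply (\ref{tree}) to $S$, and let
$$
\varphi_0=\frac b{z-y}+\sum_{a\in P\setminus S}\frac{m_a}{z-a} .
$$
We have $|m(S_a)|\min\{|a-a'|,r\}\leq t(S_a)\leq t/K$, so (\ref{dipole}) gives the third inequality.
\end{proof}

We can now prove the main estimate.

\begin{thm} \label{key}
Let $R$ be a rational map which is not postcritically finite, and let $N$ be large enough. Let $q$ be a meromorphic quadratic differential with at most $N$ poles, all simple, such that
$$
\|q-R_*q\|\leq1\qquad\text{and}\qquad|\Res_xq|\leq\max_{0\leq j\leq N}|DR^j(x)|\ \text{ at every pole }x .
$$
Then $\|q\|\leq e^{C(\ln N)^3}$.
\end{thm}

\begin{proof}
Some point of the sphere is at distance at least $1/N$ from all the poles. Let $h$ be the map $z\mapsto8Nz$ followed by a rotation taking $\infty$ to this point. Then $|Dh|\leq16N$ and $h^*q=\varphi\,dz^2$, where $\varphi=\sum_{a\in P}m_a/(z-a)$ with $P\subset\overline\D_{1/4}$, and $\varphi=O(z^{-4})$ at infinity. In particular $\sum m_a=0$, and the maximum principle for $z^4\varphi$ gives $\|q\|\leq C\int_\D|\varphi|$. The hypothesis on the residues becomes
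\begin{equation} \label{res}
|m_a|\leq\max_{j\leq N}|DF_j(a)| ,
\end{equation}
so $\sum|m_a|\leq16N^2L^N\leq e^{N^2}$.

Let $I=\lceil A(\ln N)^2\rceil$, $p=8I$ and $K=2^p$. Here $A\geq1$ will be chosen at the end, and the other constants do not depend on it. It is enough to show that $\int_\D|\varphi|\leq C_0N^{p+3}K$. Suppose not, and let $y,r,b,t,\varphi_0$ be given by Lemma \ref{cluster}.

\emph{A scale of moderate growth.} The function $\Phi=(z-y)^2\varphi_0$ is holomorphic on $B(y,r)$, with $\Phi(y)=0$ and $\Phi'(y)=b$. Let $M(s)$ be its maximum modulus on $\overline{B(y,s)}$. Then $M(s)\geq|b|s=ts/r$, while $M(r/2)\leq CN^{p+3}t$ by (\ref{cl}) and the mean value property. Thus
$$
\frac{M(r/2)}{M(4^{-I}r/2)}\leq CN^{8I+3}4^I\leq N^{9I} .
$$
Since $4^I=K^{1/4}$, there exists $s$ with $K^{-1/4}r/2\leq s\leq r/8$ such that $M=M(s)$ satisfies
\begin{equation} \label{doubling}
M(4s)\leq N^9M,\qquad M\geq K^{-1/4}t/2 .
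\end{equation}

\emph{An expanded disk.} Let $0\leq u\leq1$ be a smooth function supported in $B(y,s/2)$, with $u(y)=1$ and $|\op u|\leq C/s$. By (\ref{cl}),
$$
\Big|\sum_{a\in P}m_au(a)-b\Big|=\frac1\pi\Big|\int(\varphi-\varphi_0)\,\op u\Big|\leq\frac{CN^3|b|r}{Ks}\leq\frac{|b|}2 .
$$
So some pole $a\in B(y,s/2)$ has $|m_a|\geq|b|/(2N)$, and therefore $|m_a|s\geq K^{3/4}/(4N)\geq2\rho N$. By (\ref{res}), the disk $B(a,s/2)\subset B(y,s)$ is $N$-expanded.

\emph{Avoiding the zeros.} By (\ref{doubling}) and Jensen's formula, the number $k$ of zeros of $\Phi$ in $B(y,2s)$ is at most $C\ln N$. One of them is $y$. Apply Lemma \ref{many} with $k+1$ points. One of these points, say $x\in B(y,s)$, is at distance at least $N^{-C}s$ from all the zeros, and
\begin{equation} \label{large}
|DF_j(x)|\geq e^{N/C}/(Cs)\quad\text{for some }j\leq2N .
\end{equation}
Divide $\Phi$ by the Blaschke product for $B(y,4s)$ with those $k$ zeros. The quotient has no zeros in $B(y,2s)$, is bounded by $N^9M$, and has modulus at least $M$ somewhere in $\overline{B(y,s)}$. By Harnack's inequality its modulus at $x$ is at least $N^{-C}M$. Each Blaschke factor has modulus at least $N^{-C}$ at $x$. Hence, for some $C_1\geq1$ depending only on $R$,
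$$
|\varphi_0(x)|\geq\theta M/s^2,\qquad\theta=e^{-C_1(\ln N)^2}.
$$
On $B(x,|x-y|/2)$ we have $|\varphi_0|\leq N^CM/s^2$. So Cauchy's estimate gives
\begin{equation} \label{const}
|\varphi_0-\varphi_0(x)|\leq N^C\theta\,|\varphi_0(x)|\quad\text{on }B(x,\theta^2s).
\end{equation}

\emph{Cancellation.} By (\ref{large}), the disk $B(x,\theta^2s)$ is $2N$-expanded. Apply Lemma \ref{cancel} to it, with the constant $\varphi_0(x)$. Since $N^C\theta\to0$, (\ref{const}) shows that the contribution of $\varphi_0-\varphi_0(x)$ is at most half of the left hand side. Using (\ref{cl}), (\ref{doubling}) and $t\geq K$, we get
$$
\frac{\theta^5K^{-1/4}t}{CN^2}\leq4N+1+4C_0N^3\frac tK\leq CN^3\frac tK .
$$
Thus $K^{3/4}\leq CN^5e^{5C_1(\ln N)^2}$. But $K^{3/4}\geq e^{4A(\ln N)^2}$, so this is false for $A=2C_1$ and large $N$.
\end{proof}

\subsection{Infinitesimal perturbations}

From now on $R$ is any rational map which is not a flexible Latt\`es map. Since $DR(c)=0$ at a critical point, the sum (\ref{speed}) telescopes for coboundaries:
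\begin{equation} \label{cob}
v=\alpha\circ R-DR\,\alpha\quad\text{implies}\quad\partial_vR^m(c)=\alpha(c_m).
\end{equation}
For a bounded Beltrami differential $\sigma$, let $w_\sigma=\beta_\sigma\circ R-DR\,\beta_{R^*\sigma}$. Then $\op w_\sigma=0$, so $w_\sigma\in T_R\Rat_d$, and
\begin{equation} \label{wsigma}
w_\sigma=\beta_{\sigma-R^*\sigma}\circ R+\big(\beta_{R^*\sigma}\circ R-DR\,\beta_{R^*\sigma}\big).
\end{equation}
Let $E\subset T_R\Rat_d$ be the space of all $w_\sigma+\gamma\circ R$, where $\gamma$ is a holomorphic vector field on $\overline\C$.

\begin{thm} \label{real}
The conclusion of Theorem \ref{A} holds. Moreover, if $v=\beta\circ R$ for a qc vector field $\beta$, then $w$ can be chosen in $E$.
\end{thm}

\begin{proof}
Given a quasiregular $v$, let $\sigma=\op v/DR$. Then $w_0=v-DR\,\beta_\sigma$ is holomorphic, $\|w_0\|\leq C\|v\|$, and
$$
v=w_0+\beta_\sigma\circ R-(\beta_\sigma\circ R-DR\,\beta_\sigma).
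$$
By (\ref{cob}), it is enough to treat the case $v=\beta\circ R$.

For each critical point $c$ and each $1\leq m\leq n$, let $a_{c,m}$ be a covector at $c_m$, not all of them zero. Let
$$
\Lambda(v)=\sum_{c,m}a_{c,m}(\partial_vR^m(c)),\qquad\eta=\sum_{c,m}|a_{c,m}|+\sup_{w\in E,\ \|w\|\leq1}|\Lambda(w)| .
$$
Consider the tuples $(\partial_wR^m(c)+e_{c,m})_{c,m}$ with $w\in E$, $\|w\|\leq1$ and $|e_{c,m}|\leq1$. They form a compact, convex and balanced set, whose support function is $\eta$. By the Hahn--Banach Theorem, we only need to show that
\begin{equation} \label{dual}
|\Lambda(\beta\circ R)|\leq e^{C(\ln n)^3}\eta\,\|\beta\| .
\end{equation}

By (\ref{beta}), there is a meromorphic quadratic differential $q$ with $\int q\,\sigma=\Lambda(\beta_\sigma\circ R)$ for all $\sigma$. Its poles are simple, and lie among $0$, $1$, $\infty$ and the points $c_k$, $1\leq k\leq n$. If $\gamma$ is the holomorphic vector field which agrees with $\beta$ at $0$, $1$ and $\infty$, then
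\begin{equation} \label{pair}
\Lambda(\beta\circ R)=\int q\,\op\beta+\Lambda(\gamma\circ R),\qquad|\Lambda(\gamma\circ R)|\leq C\eta\sup|\beta| .
\end{equation}
So (\ref{dual}) will follow from $\|q\|\leq e^{C(\ln n)^3}\eta$. Applying $\Lambda$ to (\ref{wsigma}) and using (\ref{cob}), we get $|\int q\,(\sigma-R^*\sigma)|\leq C\eta\|\sigma\|_\infty$, that is,
$$
\|q-R_*q\|\leq C\eta .
$$

If $R$ is postcritically finite, $q$ belongs to a finite dimensional space which does not depend on $n$. By Thurston's lemma (\cite{DH}, \cite{E}), only flexible Latt\`es maps have a non-zero integrable meromorphic quadratic differential fixed by $R_*$. So $\|q\|\leq C\eta$ in this case.

Otherwise, recall that $\int q\,\op\beta=-\pi\sum_x(\Res_xq)(\beta(x))$ for smooth $\beta$. Taking in (\ref{pair}) a field $\beta$ supported very close to a pole $x$, we obtain
$$
|\Res_xq|\leq Cn\eta\max_{0\leq j\leq n}|DR^j(x)| .
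$$
Theorem \ref{key}, applied to $q/(Cn\eta)$ with $N=\lceil Cn\rceil$, concludes the proof.
\end{proof}

\begin{cor} \label{trans}
Let $X$ be a set of critical points, let $n\geq2$ and $0<\delta\leq1$, and let $1\leq m(c)\leq n$ for $c\in X$. Assume that for each $c\in X$,
\begin{itemize}
\item $\dist(c_1,c'_k)\geq\delta$ whenever $c'\in X$, $1\leq k\leq m(c')$ and $(c',k)\neq(c,1)$,
\item $|DR^{m(c)-1}(c_1)|\geq CQ(n)/\delta$.
\end{itemize}
Then for any vectors $e_c$ at the points $c_1$, with $|e_c|\leq1$, there exists $w\in E$ such that $\|w\|\leq CQ(n)/\delta$ and
$$
\partial_wR^{m(c)}(c)=DR^{m(c)-1}(c_1)\,e_c,\qquad c\in X .
$$
\end{cor}

\begin{proof}
Take $\beta$ supported in the disks $B(c_1,\delta/2)$, with $\beta(c_1)=e_c$ and $\|\beta\|=O(1/\delta)$. Then $\beta\circ R$ solves the equations. If $C$ is large, Theorem \ref{real} gives $w\in E$ which solves them after a change of at most $1/2$ in each $e_c$. Repeat the argument with the errors, and sum the resulting geometric series.
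\end{proof}

\begin{rem}
For a flexible Latt\`es map, Theorem \ref{A} fails for every subexponential $Q$. Indeed, the $2d-2$ functionals $\mu_c(v)=\lim DR^{n-1}(c_1)^{-1}\partial_vR^n(c)$ converge exponentially fast, and they are independent on quasiregular vector fields. The conclusion of Theorem \ref{A} would make them independent on $T_R\Rat_d$. But they all vanish on the four dimensional space tangent to the Latt\`es maps.
\end{rem}

\subsection{Exponential growth} \label{growth}

Corollary \ref{trans} says little when the critical orbit is very recurrent. In this case we look for another place where the orbit is well separated from its past.

\begin{lemma} \label{past}
Let $c$ be a critical point such that $|\partial_{\beta\circ R}R^n(c)|\leq e^{o(n)}\|\beta\|$, uniformly over smooth vector fields $\beta$. Then $G_n(c)\leq e^{o(n)}$.
\end{lemma}

\begin{proof}
Suppose that for some $\chi>0$ and infinitely many $n$ there exists $1\leq k_0<n$ with $|DR^{n-k_0}(c_{k_0})|\geq e^{2\chi n}$. All limits below are taken along subsequences of those $n$.

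\emph{Step 1: a piece of orbit with small distortion.} For $k_0\leq j\leq n$ let $H_n(j)=\frac1n\ln|DR^{j-k_0}(c_{k_0})|$. The function $j\mapsto\frac{j-k_0}n\ln L-H_n(j)$ is non-decreasing, with values in $[0,\ln L]$. By Helly's Theorem we may assume that $k_0/n\to s_0<1$, and that there is a function $H$ on $(s_0,1)$, equal to a linear function minus a non-decreasing one, with the following property. If $j/n\to u\in(s_0,1)$, then the limit points of $H_n(j)$ lie in $[H(u^+),H(u^-)]$.

We have $\int H'\geq H(1^-)-H(s_0^+)\geq2\chi$, so $H'\geq2\chi$ on a set of positive measure. Hence there exist $\epsilon>0$ and a set $Z\subset(s_0+\epsilon,1-\epsilon)$ of positive measure such that, for $t\in Z$ and $|u-t|\leq\epsilon$,
\begin{equation} \label{diff}
H'(t)\geq2\chi,\qquad|H(u^\pm)-H(t)-H'(t)(u-t)|\leq\chi|u-t|/4 .
\end{equation}
Fix a density point $s\in Z$, and let $Z'=Z\cap(s,s+\epsilon)$. The function $h(t)=H(t)-H(s)$ is positive and strictly increasing on $Z'$.

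As in Pliss' Lemma, let $k\in[sn,(s+\epsilon)n]$ minimize $H_n(k)-\chi k/n$. By (\ref{diff}), $k/n\to s$. Let $\Delta_j=|DR^j(c_k)|$. For $t\in Z'$, write $h=h(t)$ and $m=\lfloor(t-s)n\rfloor$. For large $n$,
\begin{equation} \label{window}
\Delta_j\geq e^{\chi j}\ \ (j\leq m),\qquad\Delta_m=e^{hn+o(n)},\qquad\max_{j<m}\frac{\Delta_j}{|DR(c_{k+j})|}\leq e^{hn+o(n)} .
\end{equation}
To check the last inequality, note that the quotient equals $\Delta_j^2/\Delta_{j+1}$. If $(k+j)/n\to u\in[s,t]$, its exponential rate is at most $2H(u^-)-H(u^+)-H(s)$, which is at most $h$ by (\ref{diff}).

Fix $\theta>0$. Since $|DR|$ is Lipschitz, (\ref{window}) and induction on $j$ show that $|DR^j|=(1+o(1))\Delta_j$ on $B(c_k,e^{-(h+\theta/2)n})$, uniformly for $j\leq m$, and that the images of this disk are exponentially small. A holomorphic function with almost constant modulus is almost constant on a smaller disk. So
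\begin{equation} \label{dist}
\dist(R^j(y),R^j(y'))=(1+o(1))\,\Delta_j\dist(y,y')
\end{equation}
for $j\leq m$ and $y,y'\in B(c_k,e^{-(h+\theta)n})$.

\emph{Step 2: the earlier orbit leaves no gaps.} For $\eta>0$, let $i(\eta)\leq k$ be the first $i\geq1$ such that $c_i\in B(c_k,e^{-\eta n})$. We claim that if $t\in Z'$ and $0<\theta<h/3$, then
\begin{equation} \label{nogap}
i(h-3\theta)<i(h+\theta)\quad\text{for large }n .
\end{equation}
Otherwise both sides are equal to some $i$ along a subsequence. Let $y=c_i$. We may assume that $y\to y_*$, and we fix a coordinate $z$ near $y_*$. Let $\beta(z)=u((z-y)/\delta)$, where $u$ is a fixed smooth function supported in $\D$ with $u(0)=1$, and $\delta$ is either $e^{-(h-2\theta)n}$ or $e^{-(h-\theta)n}$. Then $\beta$ vanishes at $c_1,\ldots,c_{i-1}$, so
$$
\partial_{\beta\circ R}R^{i+m}(c)=DR^m(y)\,W,\qquad W=\sum_{j=0}^mDR^j(y)^{-1}\beta(R^j(y)).
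$$
The terms of $W$ are $O(e^{-\chi j})$, so its limit can be computed term by term. If $y_*$ is not periodic, then $W\to1$. Suppose that $y_*$ has period $\tau$ and multiplier $\mu$. Then $|\mu|>1$, only the terms $j=l\tau$ contribute, and $R^{l\tau}(y)-y=(\mu^l-1+o(1))(y-y_*)$ for each $l$. If $|y-y_*|\leq e^{-(h-3\theta/2)n}$, take the larger value of $\delta$; then $W\to(1-1/\mu)^{-1}$. If not, take the smaller one; then $W\to1$.

In all cases $|\partial_{\beta\circ R}R^{i+m}(c)|\geq e^{hn-o(n)}$. Since $i+m\leq n$ and $\|\beta\|=O(e^{(h-\theta)n})$, this contradicts the hypothesis and proves (\ref{nogap}).

\emph{Step 3: there are too many returns.} Fix $t_0<t_1$ in $Z'$ such that $Z'$ has infinitely many points larger than $t_1$. Fix $0<\kappa<t_0-s$ with $\kappa\ln L<(h(t_1)-h(t_0))/2$. Choose further points $t_1<t_2<\dots<t_l$ of $Z'$, with $l>3+2/\kappa$. Let $h_a=h(t_a)$, and take $\theta>0$ such that $10\theta$ is smaller than all the differences $h_{a+1}-h_a$.

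By (\ref{nogap}), the times $i_a=i(h_a-3\theta)$, $1\leq a\leq l$, are strictly increasing, and
$$
e^{-(h_a+\theta)n}\leq\dist(c_{i_a},c_k)\leq e^{-(h_a-3\theta)n}.
$$
For some $a$ we have $i_{a+2}-i_a\leq\kappa n$. Let $y_1,y_2,y_3$ be the corresponding three points, so that $\dist(y_2,y_3)=o(\dist(y_1,y_2))$. Let $g_1=R^{i_{a+1}-i_a}$ and $g_2=R^{i_{a+2}-i_{a+1}}$.

The map $g_2$ is $L^{\kappa n}$-Lipschitz and takes $y_2$ to $y_3$. So $g_2(y_1)$, as well as $y_1$ and $y_2$, lies in $B(c_k,e^{-(h_0+\theta)n})$. By (\ref{dist}) for $t_0$, both $g_1$ and $g_2$ expand distances in this disk by at least $e^{\chi/2}$. Since they commute, $g_1$ takes $g_2(y_1)$ to $y_3$ and $y_1$ to $y_2$. Hence $\dist(g_2(y_1),y_1)\leq\dist(y_2,y_3)$, and
$$
e^{\chi/2}\dist(y_1,y_2)\leq\dist(g_2(y_1),y_3)\leq\dist(y_1,y_2)+2\dist(y_2,y_3).
$$
This is false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
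One implication follows from $S_n(c)\leq nG_n(c)$. Assume that $\limsup\frac1n\ln G_n(c)>0$. If $\partial_wR^n(c)$ were subexponential for all $w$ in a basis of $E$, Theorem \ref{real} would give the hypothesis of Lemma \ref{past}. So there exist $w=w_\sigma+\gamma\circ R$ and $\kappa>0$ such that $|\partial_wR^n(c)|\geq e^{3\kappa n}$ for infinitely many $n$. This proves the other implication.

Let $h_\lambda$ and $\tilde h_\lambda$ be the quasiconformal maps which fix $0$, $1$, $\infty$ and have Beltrami differentials $\lambda\sigma$ and $\lambda R^*\sigma$. Then $R_\lambda=\exp(\lambda\gamma)\circ h_\lambda\circ R\circ\tilde h_\lambda^{-1}$ is a holomorphic family of rational maps tangent to $w$, with a critical point $c(\lambda)=\tilde h_\lambda(c)$. Let $u_n(\lambda)=R_\lambda^n(c(\lambda))$, so that $u_n'(0)=\partial_wR^n(c)$.

The functions $\zeta\mapsto u_n(e^{-2\kappa n}\zeta)$ do not form a normal family at $0$. By Zalcman's lemma, along a subsequence there are affine maps $\lambda_n$, with $\lambda_n=o(e^{-2\kappa n})$ on compact sets, such that $u_n\circ\lambda_n$ converges to a non-constant map $U:\C\to\overline\C$. The point $c$ is not periodic, since $G_n(c)$ is unbounded. So it is not exceptional, and $R^{-l}(c)$ has at least three points for some $l$. By Picard's Theorem, $R^l\circ U=\lim u_{n+l}\circ\lambda_n$ takes the value $c$. By Hurwitz's Theorem, $u_{n+l}(\lambda)=c(\lambda)$ has a solution with $|\lambda|\leq e^{-2\kappa n}$, as required.
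\end{proof}

\appendix

\section{Appendix: unicritical polynomials}

Let $p(z)=z^d+c$, where $c$ belongs to the connectedness locus $\MM_d$. We now use the Euclidean metric, which is comparable to the spherical one near the filled-in Julia set $K(p)\subset\overline\D_2$. Let
$$
x_k=p^k(0),\qquad D_k=Dp^k(c)=\prod_{i=1}^kd\,x_i^{d-1},\qquad\xi_n=\partial_1p^n(0)=\frac{d}{dc}p_c^n(0).
$$
We first check that Theorem \ref{real} can be applied inside the unicritical family.

\begin{lemma} \label{uni}
For every qc vector field $\beta$ and $m\leq n$,
$$
|\partial_{\beta\circ p}p^m(0)|\leq CQ(n)(1+|\xi_m|)\|\beta\| .
$$
\end{lemma}

\begin{proof}
Let $E'$ be the space of vector fields $v$ such that $\partial_vp^m(0)=O(1+|\xi_m|)$. Since $E$ is finite dimensional, by Theorem \ref{real} it is enough to show that $E\subset E'$.

The space $E'$ contains the constants and, by (\ref{cob}), the coboundaries of continuous vector fields. Taking $\alpha(z)=z$ we see that it contains $z^d$. So it contains $\gamma\circ p$ for affine $\gamma$. A qc vector field has modulus of continuity $O(t\ln(1/t))$. Hence the entire function $w_\sigma$ is $O(|z|^d\ln|z|)$ at infinity, and $w_\sigma(z)-w_\sigma(0)=O(|z|^d\ln(1/|z|))$ at $0$. Thus $w_\sigma=az^d+b\in E'$.

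It remains to consider $\gamma(z)=z(z-1)$. Here we use the tame perturbations of \cite{A}. Let $\beta$ be smooth, compactly supported and equal to $\gamma$ on $\D_3$. Each orbit meets the support of $\op\beta$ a bounded number of times, so $\sigma=\sum_{j\geq0}(p^j)^*\op\beta$ is bounded. We have $\beta=\beta_{\sigma-p^*\sigma}$, so (\ref{wsigma}) shows that $\beta\circ p\in E'$. Since $\beta=\gamma$ on $K(p)$, we get $\gamma\circ p\in E'$.
\end{proof}

Assume now that $p$ has no attracting cycle in $\C$. We will use three estimates of Levin, Przytycki and Shen (\cite{LPS}, Theorem 1.1 and the lemmas on close returns in \S2 and \S4), stated here for the critical orbit. For every $\lambda>1$ there exists $\delta>0$ such that, for $0<j\leq k$,
\begin{enumerate}
\item[(a)] $|D_k|\geq\delta\lambda^{-k}$,
\item[(b)] if $|x_j|=\min_{j\leq i\leq k}|x_i|$, then $|D_k|\geq\delta\lambda^{j-k}|D_j|$,
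\item[(c)] if $|x_k|=\min_{j\leq i\leq k}|x_i|\leq\delta$, then $|D_{k-1}|\geq\delta\lambda^{j-k}|D_{j-1}|$.
\end{enumerate}
We also need an observation of Przytycki \cite{P}:
\begin{enumerate}
\item[(d)] if $0\leq j<k$ and $|x_j|,|x_k|\leq r$ with $r$ small, then $k-j\geq C^{-1}\ln(1/r)$.
\end{enumerate}
Indeed, otherwise $p^{k-j}$ would map $\D_{2r}$ compactly into itself.

\begin{proof}[Proof of Theorem \ref{C}]
Since $\xi_m=D_{m-1}\sum_{k<m}D_k^{-1}$, (a) gives
$$
\max_{m\leq n}|\xi_m|\leq e^{o(n)}\max_{m<n}|D_m| .
$$
For the reverse inequality, fix $\epsilon>0$. We will show that every sequence $n\to\infty$ has a subsequence along which
\begin{equation} \label{goal}
\max_{m<n}|D_m|\leq e^{d\epsilon n+o(n)}\max_{m\leq n}|\xi_m| .
\end{equation}

By (d), there are boundedly many times $0<k_1<\dots<k_l<n$ with $|x_{k_i}|\leq e^{-\epsilon n/2}$, and $n/k_i$ is bounded. We may assume that $l$ is constant and that the limits
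$$
a_i=\lim\frac1n\ln|x_{k_i}|,\qquad b_i=\lim\frac1n\ln|D_{k_i}|
$$
exist. By (a), they are finite and $b_i\geq0$. Let $i$ be the first index with $a_i\leq-\epsilon$ and $b_i=0$, and let $k=k_i$. If there is no such index, let $k=n$.

Let $\beta$ be supported in $B(c,e^{-d\epsilon n})$, with $\beta(c)=1$, $|\beta|\leq1$ and $\|\beta\|\leq Ce^{d\epsilon n}$. For $m<k$,
$$
\partial_{\beta\circ p}p^{m+1}(0)=D_m\Big(1+\sum_{j=1}^m\frac{\beta(x_{j+1})}{D_j}\Big)=(1+o(1))D_m .
$$
Indeed, a non-zero term has $|x_j|<e^{-\epsilon n}$, and then $D_j$ is exponentially large by the choice of $k$. By Lemma \ref{uni}, and since $\xi_1=1$, $\max_{m<k}|D_m|$ is bounded by the right hand side of (\ref{goal}). If $k=n$ we are done. If not, we will show that the orbit is trapped from time $k$ until time $n$, so that its derivative stops growing.

Let $r=|x_k|$. We claim that for some $\theta>0$ and large $n$,
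\begin{equation} \label{gap}
|x_j|\geq re^{2d\theta n},\qquad0<j<k .
\end{equation}
Otherwise, let $0<j<k$ minimize $|x_j|$. Along a subsequence, $j=k_{i'}$ with $i'<i$ and $a_{i'}\leq a_i$. If $|x_j|\leq r$, then (b) gives $|D_j|\leq e^{o(n)}|D_k|$. If $|x_j|>r$, then $a_{i'}=a_i$ and (c) gives the same inequality. So $b_{i'}=0$, contrary to the choice of $i$.

By (\ref{gap}), (c) and $b_i=0$, for $0<j\leq k$ we have
$$
r^d|D_{j-1}|\leq e^{o(n)}r^d|D_{k-1}|=e^{o(n)}r .
$$
So the quotients $r^de^{d\theta n}|D_{j-1}|/|x_j|$, $0<j<k$, are uniformly exponentially small. By induction, $Dp^j=(1+o(1))D_j$ on $B(c,r^de^{d\theta n})$ for all $j<k$. In particular, if $|z|\leq re^{o(n)}$ then
$$
|p^k(z)|\leq r+2|D_{k-1}||z|^d\leq re^{o(n)},\qquad
|Dp^k(p(z))|\leq2d\,|D_{k-1}||p^k(z)|^{d-1}\leq e^{o(n)} .
$$
Apply this successively to $z=0,x_k,x_{2k},\ldots$. Since $n/k$ is bounded, we get $|D_{sk+j}|\leq e^{o(n)}|D_j|$ for $0\leq j<k$ and $sk+j<n$. This proves (\ref{goal}).

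Finally, both upper exponents in the statement are non-negative: for $D_n$ this is (a), and $\xi_n$ cannot tend to $0$ because $\xi_{n+1}=1+Dp(x_n)\xi_n$. So they equal the upper exponents of the corresponding maxima, which coincide.
\end{proof}

\begin{rem}
Taking $\beta$ in Lemma \ref{uni} supported in a disk around $c$ which contains none of $x_2,\ldots,x_n$, we get for every $c\in\MM_d$ and $n\geq2$
$$
1+|\xi_n|\geq e^{-C(\ln n)^3}|D_{n-1}|\min_{0<k<n}|x_k|^d .
$$
This is a criterion for $\xi_n$ to be unbounded which does not require a positive Lyapunov exponent. It gives no information when $D_n$ grows only polynomially.
\end{rem}

\begin{problem}
Does Theorem \ref{A} hold with $Q(n)=n^C$? Can the error $o(n)$ in Theorem \ref{C} be replaced by $O(\ln n)$?
\end{problem}

\end{document}
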